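\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amsthm,amssymb,booktabs,braket}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\fro}[1]{\lVert #1\rVert_{\mathrm F}}
\DeclareMathOperator{\spn}{span}

\title{Quantum Time-Space Tradeoffs for Every Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Beame, Kornerup, and Whitmeyer showed that quantum circuits have no asymptotic time-space advantage in multiplying a vector by a sufficiently rigid matrix. We remove the hypothesis on the matrix.

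Let $A$ be any $m\times n$ matrix over $\F_d$. Suppose that a quantum circuit with a fixed output schedule computes $Ax$ with $T$ queries, $S$ qubits, and success probability at least $2^{-S}$. We prove that a deterministic linear straight-line program then computes $Ax$ with $(1+\varepsilon)\frac{d}{d-1}T+n$ queries and $O_\varepsilon(S)$ bits. The constant $\frac{d}{d-1}$ is optimal. For circuits whose output schedule depends on the input, we give a simulation that loses a factor $O(\log n)$ in each of time and space. As an application, we exhibit a matrix and a space bound for which the quantum time is $\Theta(n^{3/2})$, although the rigidity bound is $O(n^{4/3})$ on every submatrix.

We also prove the tradeoff $T=\Omega(n^{2.5}/S^{1/4})$ for Boolean matrix multiplication for all quantum circuits. It was known only for fixed output schedules.

The sharp simulation rests on a new way of assigning weights to the queries of a quantum circuit. We tune the phases of the circuit to maximize its success probability, and then apply the boundary Schwarz lemma. This gives one set of weights that satisfies the lower bounds for all time scales at once.
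\end{abstract}

\section{Introduction}

A great many computations, from Fourier transforms to the encoding of linear codes, apply a fixed matrix $A$ to an input vector $x$. When memory is scarce, the cost of such a computation lies in reading the input over and over. We ask whether there is any matrix for which a quantum computer can substantially reduce this cost.

Classical time-space lower bounds for these problems go back to Yesha~\cite{Yes84} and Abrahamson~\cite{Abr91}, who used the method of Borodin and Cook~\cite{BC82}. Klauck, \v{S}palek, and de Wolf~\cite{KSdW07} adapted that method to quantum circuits that are \emph{output-oblivious}, meaning that each output is produced at a time fixed in advance. Hamoudi and Magniez~\cite{HM21}, building on Zhandry~\cite{Zha19}, obtained the first quantum tradeoff without this restriction.

Beame, Kornerup, and Whitmeyer~\cite{BKW24} then proved quantum versions of Abrahamson's bounds. Call a matrix \emph{$(g,h,c)$-rigid} if any $k\le g$ of its rows have rank at least $ck$ after any $h$ or fewer columns are deleted. Their matrix-vector theorem, from which most of their other tradeoffs follow, states that for such an $m\times n$ matrix and inputs from a domain of size $d$,
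\begin{equation}\label{eq:bkw}
T=\Omega(mh\log d\,/S),
\end{equation}
provided that $m$ is polynomial in $n$ and $S$ is at most a small multiple of $cg\log d$. Beame, Holman, and Kornerup~\cite{BHK26} recently gave a simpler proof for constant $d$, and proved a similar bound for almost all members of any strongly universal hash family.

These results rule out a quantum advantage when some classical algorithm happens to match the lower bound, as it does for random matrices and for the discrete Fourier transform. For a general matrix, \eqref{eq:bkw} can be far from the truth. The best algorithm may keep different partial sums for very different lengths of time, while \eqref{eq:bkw} examines time intervals of only one length.

\paragraph{Our simulations for linear maps and their methods}
We compare quantum circuits directly with the simplest classical algorithms, namely straight-line programs that store only linear forms of the input. Let $\tau_R(A)$ be the least number of input reads with which such a program computes $Ax$ using $R$ registers. Our main result, Theorem~\ref{thm:main}, says that for \emph{every} matrix $A$, an output-oblivious quantum circuit with time $T$, space $S$, and success probability $2^{-S}$ yields
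\[
\tau_R(A)\le(1+\varepsilon)\frac{d}{d-1}\,T+n\qquad\text{with } R=O_\varepsilon(S/\log d).
\]
Over $\F_2$, this means that the factor of two saved by Deutsch's algorithm is essentially the only quantum advantage available, for any linear map and at any space bound. Theorem~\ref{thm:general} covers arbitrary output schedules with logarithmic losses. Its key lemma implies \eqref{eq:bkw} with no such loss, and it can give polynomially more (Theorem~\ref{thm:example}). Table~\ref{tab} summarizes the results.

\begin{table}[t]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Problem & Output schedule & Result & Source\\ \midrule
$Ax$, rigid $A$ & any & $T=\Omega(mh\log d\,/S)$ & \cite{BKW24}\\
$Ax$, every $A$ & fixed & classical time $(1+\varepsilon)\frac{d}{d-1}T+n$, space $O_\varepsilon(S)$ & Theorem~\ref{thm:main}\\
$Ax$, every $A$ & any & classical time $O(T\log n+n)$, space $O(S\log n)$ & Theorem~\ref{thm:general}\\ \midrule
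Boolean product & fixed & $T=\Omega(n^{2.5}/S^{1/4})$ & \cite{BKW24}\\
Boolean product & any & $T=\Omega(n^{2.5}/S^{1/4})$ & Theorem~\ref{thm:boolean}\\ \bottomrule
\end{tabular}
\caption{Consequences of a quantum circuit with time $T$, space $S\ge\log m$, and success probability at least $2^{-S}$. The linear maps in this table are over $\F_d$.}
\label{tab}
\end{table}

The main difficulty is to make the lower bounds for different time scales add up. For a classical algorithm one simply counts the queries made to each variable in each interval. The usual quantum substitute is the query magnitude, which also underlies Las Vegas complexity~\cite{BY23}, but it says little about a success event of probability $2^{-S}$. We instead insert a free phase for each variable at each step, and choose the phases to maximize the success probability. At the maximum, the derivatives with respect to these phases are nonnegative weights of total mass $T$. Julia's boundary form of the Schwarz lemma converts exponentially small bounds on guessing into lower bounds on these weights. Rounding the weights gives a classical order of reads, and linear algebra then finds a small-space program that uses that order.

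\paragraph{General bounds for Boolean matrix multiplication}
The bound $T=\Omega(n^{2.5}/S^{1/4})$ of~\cite{BKW24}, like the weaker one of~\cite{KSdW07}, chooses its hard inputs after seeing which outputs a time interval produces. It therefore applies only to output-oblivious circuits. Beame, Kornerup, and Whitmeyer~\cite{BKW26} later proved selective direct product theorems, and noted that these alone do not remove the restriction. We remove it by giving one input distribution that is hard for all sets of outputs.

\paragraph{What remains open}
We do not know whether the logarithmic losses in Theorem~\ref{thm:general} are necessary, or whether the Boolean bound is tight for intermediate $S$. As in all the work above, the model is nonuniform and time counts queries only.

\section{Preliminaries}

Logarithms are base 2 unless stated otherwise. Let $\F$ be any field and let $D\subseteq\F$ be a finite set of size $d\ge2$, with a fixed bijection $\nu:D\to\Z_d$. Let $\omega=e^{2\pi\mathrm i/d}$. For $A\in\F^{m\times n}$ define $f_A:D^n\to\F^m$ by $f_A(x)=Ax$.

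\paragraph{Space-bounded quantum circuits}
We use the model of~\cite{BKW24}, except that we allow any number of outputs per layer. A circuit with space $S$ has a memory $\calM$ of dimension at most $2^S$, with basis $\ket{i,\alpha,\mu}$, where $i\in[n]$, $\alpha\in\Z_d$, and $\mu$ is the workspace. In particular $S\ge\log(nd)$. A query applies
\[
\calO_x\ket{i,\alpha,\mu}=\omega^{\alpha\nu(x_i)}\ket{i,\alpha,\mu}.
\]
We write $P_i$ for the projector onto query index $i$.

A circuit with time $T$ has layers $0,\dots,T$. Each layer other than layer $0$ begins with a query. Every layer ends with an input-independent operation that may measure, reset qubits, and write outputs. We represent this operation by an isometry $V_t:\calM\to\calM\otimes\calE_t$. The register $\calE_t$ is never used again, and its standard basis determines the outputs of layer $t$. The final state is
\[
\Phi_x=V_T\calO_x\cdots V_1\calO_xV_0\ket{\mathrm{start}}.
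\]
The circuit \emph{succeeds} if it outputs every coordinate and all of its outputs are correct. For $f_A$ it suffices to measure the success probability on a uniformly random $x\in D^n$. The circuit is \emph{output-oblivious} if each coordinate is always output in the same layer.

To handle the input-dependent state at the start of a time interval we use the Frobenius norm. If $K$ is a linear map with domain $\calM$ and $\phi$ is a unit vector in $\calM\otimes\calE$, then
\begin{equation}\label{eq:advice}
\norm{(K\otimes I)\phi}\le\fro{K},\qquad\text{and}\qquad \fro{K}^2\le2^S\ \text{ if $K$ is an isometry.}
\end{equation}
This is the maximally mixed state argument of~\cite{Aar05,KSdW07}.

\paragraph{Linear programs}
A \emph{linear program} is a fixed sequence of instructions on $R$ registers, each of which holds an element of $\F$. An instruction reads some $x_i$ into a register, replaces a register by a fixed linear combination of registers, or outputs a register. We let $\tau_R(A)$ be the least number of reads in such a program that computes $Ax$ for all $x\in\F^n$. When $D=\F$, the program uses $R\log d$ bits, and it is a special case of an output-oblivious quantum circuit with space $O(R\log d+\log n)$.

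\paragraph{Guessing with low degree}
A function $f$ from $D^k$ to a Hilbert space $\calH$ has an expansion $f(y)=\sum_{\xi\in\Z_d^k}\hat f(\xi)\,\omega^{\sum_a\xi_a\nu(y_a)}$. Its \emph{degree} is the largest support size of a $\xi$ with $\hat f(\xi)\ne0$. The next lemma is the standard dimension bound for identifying an oracle (see~\cite{FGGS99}).

\begin{lemma}\label{lem:guess}
Let $0<\delta\le1/2$ and let $f:D^k\to\calH$ have degree less than $L=(1-\delta)(1-1/d)k$. If the $\Lambda_y$ for $y\in D^k$ are mutually orthogonal projectors on $\calH$, then
\[
\E_y\norm{\Lambda_yf(y)}^2\le d^{-\delta^3k/8}\ \E_y\norm{f(y)}^2 .
\]
\end{lemma}

\begin{proof}
Let $N$ be the number of $\xi$ with support size less than $L$. By Cauchy--Schwarz, $\norm{\Lambda_yf(y)}^2\le N\sum_\xi\norm{\Lambda_y\hat f(\xi)}^2$. Averaging over $y$ and applying Parseval's identity gives the claim with the factor $N/d^k$.

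This factor is at most the probability that a $\mathrm{Binomial}(k,1/d)$ variable exceeds $k/d+\delta k/2$. If $\log d\le4/\delta$, Hoeffding's inequality bounds it by $e^{-\delta^2k/2}\le d^{-\delta^3k/8}$. Otherwise a union bound gives $2^kd^{-\delta k/2}\le d^{-\delta k/4}\le d^{-\delta^3k/8}$.
\end{proof}

\section{Quantum matrix-vector products for arbitrary matrices}

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is a constant $C$ such that the following holds for all $\F$, $D$, and $A\in\F^{m\times n}$. If an output-oblivious quantum circuit with time $T$ and space $S$ computes $f_A$ with probability $p>0$, then
\[
\tau_R(A)\le(1+\varepsilon)\frac{d}{d-1}\,T+n\qquad\text{for } R=\left\lceil\frac{C\,(S+\log(1/p))}{\log d}\right\rceil .
\]
\end{theorem}

The key lemma concerns the following configurations, in which the outputs reveal $k$ variables one after another.

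\begin{definition}
A \emph{$k$-staircase} of an output-oblivious circuit for $f_A$ consists of layers $t_0\le t_1\le\dots\le t_k$, distinct columns $j_1,\dots,j_k$, and vectors $v_1,\dots,v_k\in\F^n$ such that, for each $a\in[k]$:
\begin{itemize}
\item $v_a$ is a linear combination of the rows of $A$ that are output in layers $t_0,\dots,t_a$, and
\item $v_a(j_a)=1$, and $v_a(j_b)=0$ for all $b>a$.
\end{itemize}
Its \emph{region} is $U=\{(t,j_a): a\in[k],\ t_0<t\le t_a\}$.
\end{definition}

\begin{lemma}\label{lem:weights}
For every $\delta\in(0,1/2]$ there is a constant $C$ such that the following holds. Given a circuit as in Theorem~\ref{thm:main} and an integer $k\ge C(S+\log(1/p))/\log d$, there are weights $w_{t,i}\ge0$ with $\sum_{i\in[n]}w_{t,i}=1$ for each $t\in[T]$, such that the region $U$ of every $k$-staircase satisfies
\[
\sum_{(t,i)\in U}w_{t,i}\ge(1-\delta)^2(1-1/d)\,k .
\]
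\end{lemma}

We prove this in Section~\ref{sec:weights}. To use it, we need a criterion for when a given order of reads can be carried out in small space. A \emph{schedule} is a sequence $u_1,\dots,u_N\in\F^n$ in which each term is either a \emph{read}, which is a standard basis vector $e_i$, or an \emph{output}, which is a row of $A$. Every row must occur as an output. An output position $r\ge s$ is \emph{fresh from $s$} if $u_r\notin\spn(u_s,\dots,u_{r-1})$.

\begin{lemma}\label{lem:schedule}
Suppose that a schedule has $T'$ reads and that, for every $s$, fewer than $k$ positions are fresh from $s$. Then $\tau_k(A)\le T'+n$.
\end{lemma}

\begin{proof}
Prepend the reads $e_1,\dots,e_n$. The hypothesis is preserved, since a position that is fresh from one of the new positions is also fresh from the old first position. For each output position $r$, let $b(r)$ be the largest $s\le r$ with $u_r\in\spn(u_s,\dots,u_{r-1})$. It exists because of the prepended reads. Write $u_r=\sum_{b(r)\le s<r}\lambda_{r,s}u_s$.

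The program goes through the positions in order, and keeps an accumulator for $r$ from position $b(r)$ until position $r$. At position $s$ it obtains the value $u_s\cdot x$. If $s$ is a read, this takes one read of the input. If $s$ is an output, the value is in the accumulator for $s$, and the program outputs it. The program then adds $\lambda_{r,s}(u_s\cdot x)$ to the accumulator of every $r$ with $b(r)\le s<r$. By the maximality of $b(r)$, all these $r$ are fresh from $s+1$. So $k-1$ registers suffice for them, and one more holds $u_s\cdot x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Lemma~\ref{lem:weights}]
Choose $\delta\le1/2$ with $(1-\delta)^{-2}\le1+\varepsilon$. Apply Lemma~\ref{lem:weights} with $k=R$, and put $\theta=(1-\delta)^2(1-1/d)$ and $W_{t,i}=\sum_{t'\le t}w_{t',i}$.

Build a schedule layer by layer. For layer $t$, first list a read of each $i$ with
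\[
\lfloor W_{t,i}/\theta\rfloor>\lfloor W_{t-1,i}/\theta\rfloor
\]
(there are none for $t=0$), and then list the rows that the circuit outputs in layer $t$. The number of reads is at most $\sum_iW_{T,i}/\theta=T/\theta$. By Lemma~\ref{lem:schedule}, it suffices to rule out $k$ positions $r_1<\dots<r_k$ that are all fresh from the same position $s$.

Suppose that there are such positions, and let $t_0$ be the layer of $s$. Let $\rho(i)$ be the first position at or after $s$ where $i$ is read, or $\infty$ if there is none. Order the columns by increasing $\rho$, breaking ties arbitrarily. The \emph{pivot} of a nonzero vector is the last column of its support in this order.

For $a=1,\dots,k$ in turn, start with $u_{r_a}$ and subtract multiples of $v_1,\dots,v_{a-1}$ until its pivot differs from all of theirs. Since $r_a$ is fresh from $s$, the vector stays outside the span of the reads at positions $s,\dots,r_a-1$ throughout. So it is nonzero, and its final pivot $j_a$ has $\rho(j_a)>r_a$. Scale it to have entry $1$ at $j_a$ and call it $v_a$.

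Let $t_a$ be the layer just before that of $\rho(j_a)$, or $T$ if $\rho(j_a)=\infty$. Reads precede outputs within a layer, so $t_a$ is at least the layer of $r_a$. Hence $v_a$ is a combination of rows output in layers $t_0,\dots,t_a$. Now renumber the triples $(v_a,j_a,t_a)$ so that the pivots appear in the column order. Then $t_0\le t_1\le\dots\le t_k$ and $v_a(j_b)=0$ for $b>a$, so we have a $k$-staircase.

Column $j_a$ is not read in layers $t_0+1,\dots,t_a$, so $W_{t_a,j_a}-W_{t_0,j_a}<\theta$. The region of the staircase therefore has weight less than $\theta k$, which contradicts Lemma~\ref{lem:weights}.
\end{proof}

\subsection{The query weights of a quantum circuit}\label{sec:weights}

Multiply each query in the region of a staircase by a variable $\zeta$. The successful part of the final state becomes a polynomial in $\zeta$. Its low-order coefficients are tiny, because they describe computations that identify $k$ variables with few queries. We want to conclude that the derivative at $\zeta=1$ is large, since derivatives are additive over regions. This conclusion is valid when $\zeta=1$ is a point of maximum modulus, by the following consequence of Julia's lemma.

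\begin{lemma}\label{lem:julia}
Let $0<\delta\le1/2$ and $L>0$. Let $g(\zeta)=\sum_\ell g_\ell\zeta^\ell$ be a polynomial with $g(1)=1$ and $|g(\zeta)|\le1$ for $|\zeta|\le1$. If $\sum_{\ell<L}|g_\ell|\le\delta^2/16$, then $\operatorname{Re}g'(1)\ge(1-\delta)L$.
\end{lemma}

\begin{proof}
Put $\eta=\delta^2/16$ and write $g(\zeta)=\sum_{\ell<L}g_\ell\zeta^\ell+\zeta^{\lceil L\rceil}h(\zeta)$. Then $|h|\le1+\eta$ on the unit circle, and hence on the disk. For $r=e^{-\delta/L}$ this gives $|g(r)|\le e^{-\delta}+2\eta<1$. In particular $g$ is not constant, so it maps the open disk into itself. By the Schwarz--Pick lemma it does not increase hyperbolic distance. Thus, for $r<u<1$,
\[
\frac{1+|g(u)|}{1-|g(u)|}\le\frac{1+|g(r)|}{1-|g(r)|}\cdot\frac{1+u}{1-u}\cdot\frac{1-r}{1+r}.
\]
As $u\to1$ we have $(1-|g(u)|)/(1-u)\to\operatorname{Re}g'(1)$. Therefore
\[
\operatorname{Re}g'(1)\ge\frac{1+r}{1-r}\cdot\frac{1-|g(r)|}{1+|g(r)|}
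\ge\frac{2L}{\delta}\Big(\tanh\frac\delta2-4\eta\Big)
\ge L\Big(1-\frac{\delta^2}{12}-\frac\delta2\Big)\ge(1-\delta)L .
\]
Here we used $\coth y\ge1/y$, $\tanh y\ge y-y^3/3$, and the fact that $(1-y)/(1+y)$ is decreasing and $2$-Lipschitz on $[0,1]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
\emph{Defining the weights.} For $z\in\mathbb C^{[T]\times[n]}$ let $Z_t=\sum_iz_{t,i}P_i$. Let $\Pi_x$ be the projector onto the basis states of $\calE_0\otimes\dots\otimes\calE_T$ in which all outputs are correct for $x$. Define
\[
\Psi(z)=d^{-n/2}\sum_{x\in D^n}\ket x\otimes\Pi_x\,V_TZ_T\calO_x\cdots V_1Z_1\calO_xV_0\ket{\mathrm{start}}.
\]
Then $\norm{\Psi(\mathbf 1)}^2=p$, and $\Psi$ is linear in $(z_{t,1},\dots,z_{t,n})$ for each $t$. So $\norm{\Psi(z)}$ is convex in each coordinate, and its maximum over the polydisk $|z_{t,i}|\le1$ is attained at a point $z^*$ with all $|z^*_{t,i}|=1$. The corresponding operators $Z_t^*$ are unitary. Replacing each $V_t$ by $V_tZ_t^*$ gives a circuit with the same time, space, and staircases, and with no smaller success probability. We may therefore assume that the maximum is attained at $z=\mathbf 1$.

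Let $G(z)=\langle\Psi(\mathbf 1)|\Psi(z)\rangle/p$. Then $G(\mathbf 1)=1$ and $|G|\le1$ on the polydisk. Define
\[
w_{t,i}=\frac{\partial G}{\partial z_{t,i}}(\mathbf 1).
\]
If only the variables of layer $t$ differ from $1$, then $G(z)=\sum_iw_{t,i}z_{t,i}$. Hence $\sum_iw_{t,i}=1$ and $\sum_i|w_{t,i}|\le1$. Together these force every $w_{t,i}$ to be real and nonnegative.

\medskip\noindent\emph{Restricting to a staircase.} Fix a $k$-staircase with region $U$. Set $z_{t,i}=\zeta$ on $U$ and $z_{t,i}=1$ elsewhere. Then $\Psi$ becomes a polynomial $\sum_\ell\zeta^\ell\Psi_\ell$, and $G$ becomes a polynomial $g(\zeta)$ with
\[
g'(1)=\sum_{(t,i)\in U}w_{t,i}\qquad\text{and}\qquad|g_\ell|\le\norm{\Psi_\ell}/\sqrt p .
\]
Let $L=(1-\delta)(1-1/d)k$. We claim that
\begin{equation}\label{eq:low}
\sum_{\ell<L}\norm{\Psi_\ell}^2\le2^Sd^{-\delta^3k/8}.
\end{equation}
Given this, Cauchy--Schwarz yields $\sum_{\ell<L}|g_\ell|\le(k\,2^Sd^{-\delta^3k/8}/p)^{1/2}$. With $u=k\log d\ge C$, the right side is at most $(u\,2^{u/C-\delta^3u/8})^{1/2}$, which is at most $\delta^2/16$ once $C$ is large in terms of $\delta$. Lemma~\ref{lem:julia} then gives $g'(1)\ge(1-\delta)L$, as required.

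\medskip\noindent\emph{Proof of \eqref{eq:low}.} Consider the part of the circuit that begins with $V_{t_0}$:
\[
K_x(\zeta)=V_TZ_T\calO_x\cdots V_{t_0+1}Z_{t_0+1}\calO_xV_{t_0}=\sum_\ell\zeta^\ell K_{x,\ell}.
\]
The state to which it is applied does not depend on $\zeta$. Let $\Pi'_x$ project onto correct outputs in layers $t_0,\dots,T$. By \eqref{eq:advice},
\begin{equation}\label{eq:suffix}
\norm{\Psi_\ell}^2\le\E_x\fro{\Pi'_xK_{x,\ell}}^2 .
\end{equation}
Fix the coordinates of $x$ outside $\{j_1,\dots,j_k\}$, and write $y_a=x_{j_a}$. The polynomial $K_{x,\ell}$ may have high degree in $y$, because queries to $j_a$ after layer $t_a$ carry no factor of $\zeta$. We remove this dependence by answering those queries from the outputs.

By the definition of a staircase,
\[
y_a=v_a\cdot x-\sum_{b<a}v_a(j_b)\,y_b-\sum_{i\notin\{j_1,\dots,j_k\}}v_a(i)\,x_i,
\]
and $v_a\cdot x$ is a fixed combination of the correct outputs of layers $t_0,\dots,t_a$. Define guesses $\hat y_1,\dots,\hat y_k$ by the same recurrence, using the outputs that the circuit actually wrote. Whenever a guess falls outside $D$, replace it by a fixed element of $D$. Then $\hat y_a$ is a function of the basis state of $\calE_{t_0}\otimes\dots\otimes\calE_{t_a}$, and $\hat y=y$ whenever the outputs are correct. Let $\Lambda_y$ project onto the basis states with $\hat y=y$. These projectors are mutually orthogonal, and $\Pi'_x\le\Lambda_y$.

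Let $\widetilde K_y(\zeta)=\sum_\ell\zeta^\ell\widetilde K_{y,\ell}$ be obtained from $K_x(\zeta)$ by using $\hat y_a$ in place of $y_a$ in the query of every layer $t>t_a$, for each $a$. Each modified query is a diagonal unitary, controlled by earlier registers $\calE_{t'}$. This operator has three properties.
\begin{enumerate}
\item $\Pi'_x\widetilde K_y(\zeta)=\Pi'_xK_x(\zeta)$. Indeed, the registers $\calE_{t'}$ are used only as controls, and for each of their basis states with correct outputs, the modified queries equal the original ones.
\item $\widetilde K_y(\zeta)$ is an isometry for $|\zeta|=1$. Averaging over the unit circle gives $\sum_\ell\fro{\widetilde K_{y,\ell}}^2\le2^S$.
\item $\widetilde K_{y,\ell}$ has degree at most $\ell$ in $y$. Indeed, $Z_t$ times the modified query of layer $t$ equals $\zeta\sum_{a:\,t\le t_a}P_{j_a}\calO_x$ plus an operator independent of $y$ and $\zeta$, and $P_{j_a}\calO_x$ depends only on $y_a$.
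\end{enumerate}
Lemma~\ref{lem:guess}, applied in the Hilbert space of operators with the Frobenius norm, now gives
\[
\sum_{\ell<L}\E_y\fro{\Pi'_xK_{x,\ell}}^2\le\sum_{\ell<L}\E_y\fro{\Lambda_y\widetilde K_{y,\ell}}^2\le d^{-\delta^3k/8}\sum_\ell\E_y\fro{\widetilde K_{y,\ell}}^2\le2^Sd^{-\delta^3k/8}.
\]
Averaging over the remaining coordinates of $x$ and using \eqref{eq:suffix} proves \eqref{eq:low}.
\end{proof}

\subsection{Related time-space tradeoffs}

For bounded error, the additive term $n$ costs only a constant factor. Over a finite field, the output-oblivious quantum tradeoff and the deterministic tradeoff of every matrix are therefore the same up to absolute constants.

\begin{corollary}
If an output-oblivious quantum circuit with time $T$ and space $S$ computes $f_A$ with probability at least $2/3$ on every input, then a linear program computes $Ax$ with $O(T)$ reads and $O(S/\log d)$ registers.
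\end{corollary}

\begin{proof}
The extra pass in Lemma~\ref{lem:schedule} can use the value $0$ for any variable whose column is zero. So it suffices to show that $A$ has $O(T)$ nonzero columns. Let $x^{(i)}$ be $x$ with $\nu(x_i)$ increased by one. If column $i$ is nonzero then $Ax\ne Ax^{(i)}$, so $\norm{\Phi_x-\Phi_{x^{(i)}}}\ge1/3$. Since $\Phi_x$ has degree at most $T$, Parseval's identity gives $\sum_i\E_x\norm{\Phi_x-\Phi_{x^{(i)}}}^2\le4T$. Hence at most $36T$ columns are nonzero.
\end{proof}

The constant $\frac d{d-1}$ in Theorem~\ref{thm:main} cannot be lowered, even if the linear program gets much more space. We prove the following in Appendix~\ref{app}.

\begin{proposition}\label{prop:tight}
Fix a finite field $D=\F_d$. For infinitely many $n$ there is an $n\times n$ matrix $A$ such that an output-oblivious quantum circuit computes $f_A$ with error $o(1)$, space $O(\log^2n)$, and time $(1-1/d+o(1))\,n^{3/2}$, while $\tau_R(A)\ge(1-o(1))\,n^{3/2}$ for all $R=o(\sqrt n)$.
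\end{proposition}

\section{Matrix-vector products with arbitrary output schedules}

\begin{theorem}\label{thm:general}
Suppose that any quantum circuit with time $T$ and space $S$ computes $f_A$ with probability $p>0$. Let $k=\lceil400(S+\log(m/p))/\log d\rceil$. For every integer $\Delta\ge1$, with $B=\lceil(n/k)^{1/\Delta}\rceil$,
\[
\tau_{(\Delta+6)k}(A)\le(8\Delta B+5)(T+1)+n .
\]
In particular, $O(k\log n)$ registers and $O(T\log n+n)$ reads suffice.
\end{theorem}

Since $\tau_2(A)\le mn$, we may assume that $T\le mn$. The theorem follows from the next lemma, which we prove in Section~\ref{sec:intervals}.

\begin{lemma}\label{lem:intervals}
In the setting of Theorem~\ref{thm:general} with $T\le mn$, the rows of $A$ can be assigned to layers so that the following holds for every interval $I\subseteq\{0,\dots,T\}$. There is a set $Q_I$ of at most $4|I|$ columns whose deletion leaves the rows assigned to $I$ with rank less than $k$.
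\end{lemma}

If $A$ is $(g,h,c)$-rigid and $\lceil k/c\rceil\le g$, the lemma says that any $\lfloor h/4\rfloor$ consecutive layers receive fewer than $\lceil k/c\rceil$ rows. This is the tradeoff \eqref{eq:bkw}. The extra strength comes from using intervals of all lengths together, in a recursion like the downward pass of a fast multipole method.

\begin{proof}[Proof of Theorem~\ref{thm:general} from Lemma~\ref{lem:intervals}]
For $j=0,\dots,\Delta$, split the layers into consecutive \emph{level-$j$} intervals of length $kB^j$, of which the last may be shorter. These intervals form a forest in which each node has at most $B$ children. For each such $I$, take the rows assigned to $I$, set their entries in $Q_I$ to zero, and fix a basis of the span of the resulting vectors. The \emph{summary} of $I$ is the list of the fewer than $k$ inner products of these basis vectors with $x$.

The program traverses the forest depth-first, and stores the summaries along the current path.
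\begin{itemize}
\item The summary of a root is computed in one pass over $x$. Since $kB^\Delta\ge n$, all roots together cost at most $T+1+n$ reads.
\item Let $I'$ be a child of $I$. The two vectors that a row assigned to $I'$ contributes to $I'$ and to $I$ differ only on $Q_I\cup Q_{I'}$. So the summary of $I'$ can be computed from the summary of $I$ and one pass over $Q_I\cup Q_{I'}$. This takes at most $8|I|$ reads, and so at most $8B(T+1)$ reads for each level.
\item At a leaf $I$, the program stores the at most $4k$ variables in $Q_I$. Together with the summary, these determine all outputs assigned to $I$. All leaves together cost at most $4(T+1)$ reads.
\end{itemize}
The number of registers is at most $(\Delta+1)k+4k+1$.
\end{proof}

\subsection{Success probability within an interval}\label{sec:intervals}

The proof uses the bucketing method of~\cite{BKW24}. We apply it to the set of rows that is actually output, so that no assumption on $A$ is needed.

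\begin{proof}[Proof of Lemma~\ref{lem:intervals}]
Fix an interval $I=\{a,\dots,b\}$ and let $t=|I|$. Call a set of rows \emph{hard} for $I$ if it has rank at least $k$ after the deletion of any $4t$ or fewer columns. For a basis state $\sigma$ of $\calE_a\otimes\dots\otimes\calE_b$, let
\[
f_\sigma(x)=\bra\sigma V_b\calO_x\cdots V_{a+1}\calO_xV_a .
\]
This operator on $\calM$ has degree at most $t$ in $x$, and $\sum_\sigma\fro{f_\sigma(x)}^2\le2^S$. Let $\chi_\sigma(x)\in\{0,1\}$ indicate that the outputs in $\sigma$ are correct for $x$.

Suppose that the set $Y$ of rows output in $\sigma$ is hard. We can then greedily choose $M=\lfloor4t/k\rfloor+1$ disjoint sets $J_1,\dots,J_M$ of $k$ columns, on each of which $Y$ has rank $k$. Note that $M\le n$. Every set of at most $t$ columns meets some $J_j$ in fewer than $k/4$ columns. By assigning each Fourier term to such a $j$, we write $f_\sigma=\sum_jf_{\sigma,j}$, where the $f_{\sigma,j}$ have disjoint Fourier supports and $f_{\sigma,j}$ has degree less than $k/4$ in the variables of $J_j$.

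Once the variables outside $J_j$ are fixed, at most one assignment to $J_j$ has $\chi_\sigma=1$. We apply Lemma~\ref{lem:guess} with $\delta=1/2$, taking $\Lambda_y$ to be the identity for that assignment and zero for the others. Together with Cauchy--Schwarz, this gives
\[
\E_x\chi_\sigma\fro{f_\sigma}^2\le M\sum_j\E_x\chi_\sigma\fro{f_{\sigma,j}}^2\le n\,d^{-k/64}\,\E_x\fro{f_\sigma}^2 .
\]
Sum over $\sigma$ and use \eqref{eq:advice}. The probability that the outputs in $I$ are correct and form a hard set is at most $n2^Sd^{-k/64}$.

There are at most $(T+1)^2\le4m^2n^2$ intervals, and $n\le2^S$. So the probability that this happens in some interval is at most $m^22^{6S}d^{-k/64}<p$. Hence there is a successful run in which no interval outputs a hard set. Assign each row to a layer in which this run outputs it.
\end{proof}

\subsection{A tight tradeoff beyond rigidity}

Let $q$ be a perfect square and let $|\F|\ge2q^3$. Take Cauchy matrices $C_0$ of size $q^3\times q^2$ and $C_1,C_2$ of size $q^2\times q^3$. All their square submatrices are nonsingular. Index their rows by $[q]^3$, $[q]^2$, and $[q]^2$ respectively. Let $A$ have one row for each $(a_1,a_2,a_3,a_4)\in[q]^4$, namely the concatenation
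\[
\big(\,C_0[a_2,a_3,a_4]\ \big|\ C_1[a_1,a_3]\ \big|\ C_2[a_1,a_2]\,\big).
\]
Thus $m=q^4$ and $n=2q^3+q^2$.

\begin{theorem}\label{thm:example}
Every quantum circuit that computes this $f_A$ with space $S=O(q\log d)$ and probability at least $2^{-S}$ has $T=\Omega(n^{3/2})$. This is tight, in that $\tau_{3q+1}(A)=O(n^{3/2})$. In contrast, for $S\ge q\log d$ and constant $c$, the bound \eqref{eq:bkw} is $O(n^{4/3})$ for every submatrix of $A$ to which it applies.
\end{theorem}

\begin{proof}
We may assume that $T\le mn$ and that $q$ is large. Apply Lemma~\ref{lem:intervals}, where now $k=O(q)$. Split the layers into \emph{short} intervals of length $\lfloor q^2/8\rfloor$, and group these $q$ at a time into $N$ \emph{long} intervals. For a short interval $I$, deleting $Q_I$ leaves at least $q^2/2\ge k$ columns of $C_0$. So the rows assigned to $I$ have fewer than $k$ distinct values of $(a_2,a_3,a_4)$. Likewise, the rows assigned to a long interval have fewer than $k$ values of $(a_1,a_3)$, and fewer than $k$ values of $(a_1,a_2)$.

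Choose a row uniformly at random, and let $I_0\subseteq I_1$ be its short and long intervals. Measure entropy in base $q$, and put $\lambda=\log_qN$ and $\kappa=\log_qk$. Then
\begin{align*}
4&\le H(I_0)+H(a_2,a_3,a_4\mid I_0)+H(a_1\mid I_0)\le\lambda+1+\kappa+H(a_1\mid I_1),\\
4&\le H(I_1)+H(a_1,a_3\mid I_1)+H(a_2\mid a_1,I_1)+H(a_4)\le\lambda+\kappa+H(a_2\mid a_1,I_1)+1 .
\end{align*}
Adding these and using $H(a_1,a_2\mid I_1)\le\kappa$ gives $6\le2\lambda+3\kappa$. Hence $N\ge q^3/k^{3/2}=\Omega(q^{3/2})$, and $T=\Omega(q^{9/2})=\Omega(n^{3/2})$. The matching program is in Appendix~\ref{app}.

Now consider a $(g,h,c)$-rigid submatrix with $m'$ rows. The theorem of~\cite{BKW24} requires in particular that $S<cg\log d\,/36$, so $g\ge\lceil4q/c\rceil$. Suppose first that $h\ge q^2$. Rows with the same $a_1$ have rank at most $2q$ once the columns of $C_0$ are deleted, so the submatrix has fewer than $\lceil4q/c\rceil$ of them. Thus $m'=O(q^2)$, while $h\le n$. Suppose instead that $h<q^2$. Rows with the same $(a_2,a_3)$ have rank at most $3q$, so in the same way $m'=O(q^3)$. In both cases $m'h\log d\,/S=O(q^4)=O(n^{4/3})$.
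\end{proof}

\section{Quantum tradeoffs for Boolean matrix multiplication}

In this section the input is a pair $A,B\in\{0,1\}^{n\times n}$, and the outputs are the entries $(A\bullet B)_{ij}=\bigvee_u(A_{iu}\wedge B_{uj})$.

\begin{theorem}\label{thm:boolean}
There is a constant $c>0$ such that the following holds. Every quantum circuit with space $S\le cn^2$ that computes $A\bullet B$ with probability at least $2^{-S}$ on every input has $T=\Omega(n^{2.5}/S^{1/4})$, whatever its output schedule.
\end{theorem}

\begin{lemma}\label{lem:boolean}
There is a constant $c_0>0$ such that, for each integer $k$ with $1\le k\le c_0n^2$, some distribution on $(A,B)$ has both of the following properties.
\begin{enumerate}
\item[(a)] With probability at least $1/2$, the product $A\bullet B$ has at least $n^2/2$ zeros.
\item[(b)] Consider any circuit with space $S$ and any interval of at most $c_0k^{3/4}n^{1/2}$ layers. The probability that the outputs in the interval are correct and include $k$ distinct zero entries is at most $2^Se^{-k/64}$.
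\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:boolean} from Lemma~\ref{lem:boolean}]
Since $2^S\ge n^2$, we may assume that $T+1\le n^3\le2^{2S}$. Let $k=320S$, and split the layers into intervals of length $\lfloor c_0k^{3/4}n^{1/2}\rfloor$. With probability at least $2^{-S-1}$ the circuit succeeds and outputs at least $n^2/2$ zeros. The probability that the event in (b) occurs in some interval is at most $2^{3S}e^{-5S}<2^{-S-1}$. So there are more than $n^2/(2k)$ intervals, which is at least $2$ for small $c$. Hence $T=\Omega(n^{2.5}/k^{1/4})$.
\end{proof}

\subsection{One hard distribution for all sets of outputs}

The distribution uses a sparse expanding matrix, similar to the one that~\cite{KSdW07} used for Boolean matrix-vector products. We place one copy in each factor. One copy makes it hard to find zeros in columns that contain few outputs, and the other does the same for rows. The split into light and heavy lines follows Abrahamson~\cite{Abr91}. The last step of the proof is a multiplicative adversary argument~\cite{Spa08} in the biased recording basis of~\cite{HM21}. It is close to the selective direct product theorem for OR in~\cite{BKW26}.

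\begin{proof}[Proof of Lemma~\ref{lem:boolean}]
Let $N=\lfloor n/2\rfloor$, $s=\lceil\sqrt{2k}\rceil$, and $b=\lfloor N/(16s)\rfloor$. For small $c_0$ we have $b\ge16$.

\medskip\noindent\emph{The distribution.} There are sets $M_1,\dots,M_n\subseteq[N]$ of size at most $b$ such that the union of any $r\le s$ of them has size at least $rb/2$. To see this, form each set from $b$ independent uniform draws. For $r$ given sets to fail, at least $rb/2$ of their $rb$ draws must repeat earlier ones. This has probability at most $2^{rb}(rb/N)^{rb/2}$. Since $\binom nr\le(9N/r)^r$ and $4rb/N\le1/4$, the total failure probability is at most
\[
\sum_{r=1}^s\Big[\frac{9N}r\Big(\frac{4rb}N\Big)^{b/2}\Big]^r\le\sum_{r\ge1}\big(144\,b\,2^{-b}\big)^r<1 .
\]
Let $M$ be the $n\times N$ incidence matrix of these sets. Let $X\in\{0,1\}^{N\times n}$ and $Y\in\{0,1\}^{n\times N}$ have independent entries, each equal to $1$ with probability $\gamma=1/(8b)$. Set
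\[
A=\begin{bmatrix}M&Y\end{bmatrix},\qquad B=\begin{bmatrix}X\\M^{\mathsf T}\end{bmatrix},\qquad\text{so that}\quad(A\bullet B)_{ij}=\bigvee_{u\in M_i}X_{uj}\ \vee\bigvee_{u\in M_j}Y_{iu}.
\]
If $n$ is odd, pad $A$ with a zero column and $B$ with a zero row. Each entry of the product is $1$ with probability at most $2b\gamma=1/4$, so (a) follows from Markov's inequality.

\medskip\noindent\emph{Zero outputs force many zero inputs.} Let $E$ be a set of $k$ output positions, and let $J(E)$ be the set of entries of $X$ and $Y$ that appear in their ORs. Call a row or column \emph{light} if it contains at most $s$ positions of $E$. At most $(k/s)^2\le k/2$ positions of $E$ lie in neither a light row nor a light column. A light column $j$ with $r$ positions contributes at least $rb/2$ entries of column $j$ of $X$ to $J(E)$. A light row $i$ contributes entries of row $i$ of $Y$ in the same way. These contributions are disjoint, so $|J(E)|\ge bk/4$.

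\medskip\noindent\emph{Finding many zero inputs is hard.} Consider an interval of $t$ layers, and start it from a fixed basis state of $\calM$. Represent each entry of $X$ and $Y$ by a qubit in the state $\ket\bot=\sqrt{1-\gamma}\ket0+\sqrt\gamma\ket1$. Let $\Gamma_1=2I-\ket\bot\!\bra\bot$, and let $\Gamma$ apply $\Gamma_1$ to all of these qubits. Then $\Gamma$ fixes the initial state and commutes with the input-independent operations.

Controlled on the memory, a query applies either a sign, or $Z=\mathrm{diag}(1,-1)$ to a single input qubit. We have $\norm{\Gamma_1^{-1}}=1$ and $\norm{\Gamma_1Z-Z\Gamma_1}=2\sqrt{\gamma(1-\gamma)}$, so $\norm{\Gamma_1Z\Gamma_1^{-1}}\le1+2\sqrt\gamma$. The joint state $\psi$ at the end of the interval therefore satisfies $\norm{\Gamma\psi}\le(1+2\sqrt\gamma)^t$.

Let $\Pi$ project onto the event that the interval claims at least $k$ distinct zeros, and that the first $k$ of them are correct. For each record of the outputs, $\Pi$ either vanishes or projects a set of at least $bk/4$ input qubits onto $\ket0$. Since $\norm{\bra0\Gamma_1^{-1}}^2=1-3\gamma/4$, we get
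\[
\norm{\Pi\psi}^2\le\norm{\Pi\Gamma^{-1}}^2\,\norm{\Gamma\psi}^2\le\exp\big(4t\sqrt\gamma-3k/128\big).
\]
This is at most $e^{-k/64}$ whenever $t\le k/(512\sqrt\gamma)$, and $k/\sqrt\gamma=\Theta(k^{3/4}n^{1/2})$. Summing over the at most $2^S$ initial basis states and applying \eqref{eq:advice} proves (b).
\end{proof}

\appendix
\section{Matching query algorithms}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
Let $q$ be a prime and $n=q^2$. Let $A$ be the $0$-$1$ incidence matrix whose rows are the non-vertical lines of the plane $\F_q^2$ and whose columns are its points. Each row has $q$ ones, and any two rows share at most one.

The quantum circuit handles the rows one at a time. It splits the support of a row into blocks of size $\lceil\log^2n\rceil$, of which the last may be smaller. It learns each block by van Dam's oracle interrogation~\cite{vD98} and adds the values to a running sum. For a block of size $b$, it prepares the uniform superposition over those $\xi\in\Z_d^b$ that have at most $t=(1-1/d)b+\sqrt{2b\ln n}$ nonzero entries. It applies the phase $\omega^{\sum_i\xi_i\nu(x_i)}$ with at most $t$ queries, and then inverts the Fourier transform. The probability of obtaining the block equals the fraction of all $\xi$ that were included, which is at least $1-n^{-4}$ by Hoeffding's inequality. This gives the stated error, space, and time.

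For the lower bound, choose $g$ with $R=o(g)$ and $g=o(q)$. A linear program contains $\lfloor n/g\rfloor$ disjoint segments that each output $g$ distinct rows. Each of these rows has at least $q-g$ \emph{private} columns, where it is $1$ and the other $g-1$ rows are $0$. Restricted to the columns that the segment does not read, the $g$ rows are spanned by the $R$ linear forms stored at its start. So at most $R$ of them have an unread private column. The total number of reads is therefore at least $\lfloor n/g\rfloor(g-R)(q-g)=(1-o(1))\,n^{3/2}$.
\end{proof}

\begin{proof}[The upper bound in Theorem~\ref{thm:example}]
Write $x=(x^0,x^1,x^2)$ according to the three blocks of columns, and split $[q]$ into $\sqrt q$ groups of size $\sqrt q$. The program has three nested loops, each of which uses $q$ registers.
\begin{enumerate}
\item For each choice of groups for $a_1$ and $a_2$, compute the $q$ corresponding entries of $C_2x^2$ in one pass of $q^3$ reads.
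\item Within this, for each group for $a_3$, compute the $q$ corresponding entries of $C_1x^1$ in one pass of $q^3$ reads.
\item Within this, for each value of $a_3$ in its group and each group for $a_4$, compute the $q$ corresponding entries of $C_0x^0$ in one pass of $q^2$ reads. Then output the $q^{3/2}$ coordinates that these choices determine.
\end{enumerate}
The three loop bodies run $q$, $q^{3/2}$, and $q^{5/2}$ times respectively. The total is $q^4+2q^{9/2}=O(n^{3/2})$ reads, with $3q+1$ registers.
\end{proof}

\end{document}
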